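\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\newcommand\bC{\mathbb C}
\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\CB{\mathcal B}
\newcommand\CD{\mathcal D}
\newcommand\CM{\mathcal M}
\newcommand\CO{\mathcal O}
\newcommand\CP{\mathcal P}
\newcommand\fg{\mathfrak g}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\sgn{\operatorname{sgn}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[The Ramanujan conjecture at the archimedean places]{On the generalized Ramanujan conjecture at the archimedean places}
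\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\bR$, and let $\pi$ be an irreducible unitary representation of $G(\bR)$ with integral, possibly singular, infinitesimal character. We prove that $\pi$ is tempered if and only if its adjoint $L$-function is holomorphic at $s=1$. In particular, $\pi$ is tempered if it is generic. This establishes the archimedean part of the generalized Ramanujan conjecture for the generic algebraic cuspidal representations of every quasi-split group over a number field, and extends Clozel's purity lemma from $GL(n)$ to all reductive groups.

The proof rests on the Hodge-theoretic unitarity criterion of Davis and Vilonen. We carry an argument of Davis and Mason-Brown onto the walls of the dominant chamber and obtain a formula for the Langlands exponent of a unitary representation. At integral infinitesimal character this formula involves only the supporting orbit and the $\tau$-invariant.
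\end{abstract}

\maketitle

\section{Introduction}

The generalized Ramanujan conjecture predicts that a globally generic unitary cuspidal representation of a quasi-split group over a number field is tempered at every place; see \cite{Sh}. At the archimedean places it contains Selberg's eigenvalue conjecture. For the \emph{algebraic} automorphic representations of \cite{Cl,BG}, which should correspond to motives, the archimedean part has a second meaning: it says that the Hodge structure read off from the Langlands parameter is pure. For the general linear group this is a basic result of Clozel.

\begin{thm*}[{\cite[Lemme 4.9]{Cl}}]
The archimedean components of an algebraic cuspidal automorphic representation of $GL(n)$ are essentially tempered.
\end{thm*}

Clozel's argument is local. The exponents of a generic unitary representation of $GL(n)$ are less than $\frac12$ in absolute value, and algebraicity confines their differences to a lattice; together these force them to vanish. For other groups, statements of this kind have come from classification theorems. The generic unitary dual of the quasi-split classical groups was found by Lapid, Mui\'c and Tadi\'c \cite{LMT}. For an arbitrary group, Salamanca-Riba \cite{SR} showed that the unitary representations with \emph{regular} integral infinitesimal character are the modules $A_{\mathfrak q}(\lambda)$ of \cite{VZ}, whose parameters are known. This leaves out the singular infinitesimal characters, which are those of the automorphic forms of irregular weight. To our knowledge the purity lemma has not been proved at such characters for general groups. The unitarity of real Arthur packets, recently established in \cite{AIMV}, produces unitary representations, whereas the problem here is to exclude them.

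We prove the lemma for all groups and all integral infinitesimal characters. Since a group that is not quasi-split has no generic representations, we also consider the corresponding condition on the parameter $\varphi$, that $L(s,\Ad\circ\varphi)$ be holomorphic at $s=1$. On a quasi-split group this characterizes the $L$-packets with a generic member \cite[Appendix B]{GI}.

\begin{thm*}[Theorems \ref{local} and \ref{global}, below]
Let $G$ be a connected reductive group over $\bR$ or $\bC$, and let $\pi$ be an irreducible unitary representation with integral infinitesimal character and Langlands parameter $\varphi$.
\begin{enumerate}
\item The representation $\pi$ is tempered if and only if $L(s,\Ad\circ\varphi)$ is holomorphic at $s=1$.
\item If $G$ is quasi-split and $\pi$ is generic, then $\pi$ is tempered.
\end{enumerate}
Consequently, a globally generic cuspidal representation of a quasi-split group over a number field that is $L$-algebraic or $C$-algebraic is essentially tempered at every archimedean place.
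\end{thm*}

\begin{rmk*}
Integrality cannot be dropped; see Remark \ref{limits}. In particular, we prove nothing about Selberg's conjecture for Maass forms that are not algebraic, or about the finite places.
\end{rmk*}

The proof is free of case analysis and has three ingredients. The first is the Hodge filtration on a Harish-Chandra module, proposed as a tool for unitarity by Schmid and Vilonen \cite{SV}. Building on \cite{ALTV}, Davis and Vilonen \cite{DV} proved a criterion which implies that the Cartan involution $\theta$ acts by a scalar on the lowest Hodge piece of a unitary module.

The second is the method by which Davis and Mason-Brown \cite{DM} proved the FPP conjecture; theirs is the closest earlier work. They showed that a unitary module whose real dominant infinitesimal character $\lambda$ has $\<\lambda,\alpha^\vee\>>1$, for a simple root $\alpha$, is cohomologically induced from a proper Levi subgroup. The idea is to compare its lowest Hodge piece with that of a module with smaller infinitesimal character. Proposition \ref{fixed} below is a version of their argument. Their theorem leaves open the vertices of the fundamental parallelepiped, where each $\<\lambda,\alpha^\vee\>$ is $0$ or $1$, and these are exactly the cases at issue for us. We observe that the comparison can be continued onto every wall that is not in the $\tau$-invariant. For integral $\lambda$ this gives the formula
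\[
\nu=\tfrac12(\kappa-\theta\kappa),\qquad \kappa=\sum_{\alpha\in\tau}\omega_\alpha,
\]
for the Langlands exponent $\nu$ of a unitary module, the $\omega_\alpha$ being the fundamental weights (Theorem \ref{exponent}).

The third ingredient relates $\tau$ to genericity. A generic representation has empty $\tau$-invariant, which gives (2). The other members of its $L$-packet need not have empty $\tau$-invariant. For (1) we show instead that $\theta\kappa\ne\kappa$ forces some root in $\tau$ to contribute a pole to the adjoint $L$-function.

\section{Langlands parameters and Hodge filtrations}

A complex group is regarded as a real group by restriction of scalars. This does not change adjoint $L$-functions. Let then $G$ be a connected reductive group over $\bR$, with dual group $G^\vee$. Let $X=X_*(T^\vee)$ be the character lattice of the abstract Cartan subgroup, and let $W$ be the Weyl group. An infinitesimal character is the $W$-orbit of some $\lambda\in X\otimes\bC$, normalized so that the trivial representation corresponds to the half sum $\rho$ of the positive roots.

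\begin{defn}
The infinitesimal character is \textbf{real} if $\lambda\in X\otimes\bR$, and \textbf{integral} if $\<\lambda,\alpha^\vee\>\in\bZ$ for every root $\alpha$.
\end{defn}

Write $W_\bR=\bC^\times\cup j\bC^\times$ for the Weil group. We recall the $L$-factors
\begin{equation}\label{factors}
L(s,|\cdot|^a\sgn^\epsilon)=\Gamma_\bR(s+a+\epsilon),\qquad
L\bigl(s,\operatorname{Ind}_{\bC^\times}^{W_\bR}z^a\bar z^b\bigr)=\Gamma_\bC(s+\max(a,b)),
\end{equation}
where $\epsilon\in\{0,1\}$ and $a,b\in\bZ$. The poles of $\Gamma_\bR$ are the even integers $\le0$, and those of $\Gamma_\bC$ are all the integers $\le 0$. Local $L$-factors have no zeros. Hence a pole of the $L$-factor of a direct summand of $\Ad\circ\varphi$ is a pole of $L(s,\Ad\circ\varphi)$.

\subsection{Localization}\label{loc}
For the rest of this section $G$ is semisimple and simply connected. Thus the fundamental weights $\omega_\alpha$ belong to $X$, and an integral infinitesimal character is real. Let $\theta$ be a Cartan involution, extended holomorphically to $G(\bC)$. Its group of fixed points $K$ is connected. Let $\delta$ be the automorphism of the based root datum induced by $\theta$.

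Let $\CB$ be the flag variety and $\CO(\mu)$ the line bundle attached to $\mu\in X$, with the convention that it has sections when $\mu$ is dominant. We have $\theta^*\CO(\mu)\simeq\CO(\delta\mu)$. Let $\CD_\lambda$ be the sheaf of twisted differential operators with infinitesimal character $\lambda$. The functor $\CM\mapsto\CM(\mu)=\CM\otimes\CO(\mu)$ is an equivalence from $\CD_\lambda$-modules to $\CD_{\lambda+\mu}$-modules.

Let $\pi$ be an irreducible representation with real infinitesimal character $\lambda$, chosen dominant. By \cite{BB}, its $(\fg,K)$-module is $\Gamma(\CM)$ for a unique irreducible $K$-equivariant $\CD_\lambda$-module $\CM$. Since $K$ is connected, $\CM$ is also irreducible as a $\CD_\lambda$-module. Its support is the closure of a $K$-orbit. Fix a point $x$ of that orbit and a $\theta$-stable maximal torus $T$ of the corresponding Borel subgroup. This identifies $X^*(T)$ with $X$, so that $\theta$ acts on $X$, and
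\begin{equation}\label{wdelta}
\theta=w\delta\quad\text{on }X,
\end{equation}
where $w\in W$ is the relative position of $x$ and $\theta x$. A root $\alpha$ is \emph{imaginary} if $\theta\alpha=\alpha$, \emph{real} if $\theta\alpha=-\alpha$, and \emph{complex} otherwise.

For a simple root $\alpha$, let $\CB\to\CB_\alpha$ be the associated $\mathbb P^1$-fibration. The \emph{$\tau$-invariant} $\tau$ is the set of simple roots $\alpha$ such that some twist $\CM(\mu)$, $\mu\in X$, is the pullback of a twisted $\CD$-module on $\CB_\alpha$. It is the same for all twists of $\CM$.

We need the following standard facts. The first is the translation principle, and the others are part of the dictionary between the classifications of Beilinson--Bernstein and of Langlands. See \cite[Chapters 7 and 8]{V81} and \cite{V83}, and \cite{V82,ABV} for the formulation in terms of the dual group.

\begin{prop}\label{standard}
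Keep the notation above.
\begin{enumerate}
\item[(a)] If $\lambda'\in\lambda+X$ is dominant, then $\Gamma(\CM(\lambda'-\lambda))\neq0$ if and only if $\<\lambda',\alpha^\vee\>>0$ for all $\alpha\in\tau$.
\item[(b)] The Langlands parameter $\varphi$ of $\pi$ can be conjugated so that $\varphi(z)=z^{\lambda}\bar z^{-\theta\lambda}\in T^\vee$ for $z\in\bC^\times$, while $\varphi(j)$ normalizes $T^\vee$ and acts on $X$ by $-\theta$.
\item[(c)] Suppose $\lambda$ is integral, and let $\alpha$ be a simple root. If $\alpha$ is complex, then $\alpha\in\tau$ if and only if $\theta\alpha$ is negative. If $\alpha$ is real, let $(-1)^{\epsilon_\alpha}$, with $\epsilon_\alpha\in\{0,1\}$, be the scalar by which $\varphi(j)$ acts on the root spaces $\fg^\vee_{\pm\alpha^\vee}$. Then $\alpha\in\tau$ if and only if the parity condition holds, that is, $\<\lambda,\alpha^\vee\>+\epsilon_\alpha$ is odd.
\end{enumerate}
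\end{prop}

We call
\begin{equation}\label{nu}
\nu=\tfrac12(\lambda-\theta\lambda)
\end{equation}
the \emph{exponent} of $\pi$. By (b), the image of $\varphi$ is bounded exactly when $\nu=0$. Thus $\pi$ is tempered if and only if $\nu=0$.

\subsection{The lowest Hodge piece}
The module $\CM$ and its twists underlie twisted Hodge modules. Each therefore has a Hodge filtration $F_\bullet$ by coherent $\CO$-submodules, canonical up to shift. We index it so that $F_0$ is the first nonzero step. The results we use are the following; they are also collected in \cite[\S2.3]{DM}.

\begin{thm}[Davis--Vilonen]\label{hodge}
Let $\CM$ be an irreducible $K$-equivariant $\CD_\lambda$-module, with $\lambda$ real and dominant and $\Gamma(\CM)\ne0$.
\begin{enumerate}
\item[(a)] {\rm\cite[\S2.2]{DV}} For $\mu\in X$ we have $F_0(\CM(\mu))=F_0\CM\otimes\CO(\mu)$.
\item[(b)] {\rm\cite[Theorem 1.6]{DV}} The sheaf $F_0\CM$ is generated by its global sections. In particular, $\Gamma(F_0\CM)\neq0$.
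\item[(c)] {\rm\cite[Theorem 1.8]{DV}} If $\Gamma(\CM)$ is unitary, then $\delta\lambda=\lambda$ and there is an isomorphism $\theta^*\CM\simeq\CM$. The resulting automorphism of $\Gamma(\CM)$ acts on $\Gamma(F_0\CM)$ by a scalar.
\end{enumerate}
\end{thm}

In the situation of (c), the isomorphism $\theta^*\CM\simeq\CM$ also shows that $\delta\tau=\tau$.

\section{The main theorems}

A representation of a quasi-split group is called \emph{generic} if its smooth vectors carry a nonzero continuous Whittaker functional for some nondegenerate character.

\begin{thm}\label{local}
Let $G$ be a connected reductive group over $\bR$, and let $\pi$ be an irreducible unitary representation of $G(\bR)$ with integral infinitesimal character and Langlands parameter $\varphi$.
\begin{enumerate}
\item The representation $\pi$ is tempered if and only if $L(s,\Ad\circ\varphi)$ is holomorphic at $s=1$.
\item If $G$ is quasi-split and $\pi$ is generic, then $\pi$ is tempered.
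\end{enumerate}
\end{thm}

The results on exponents that enter the proof are established in \S\ref{s:exponent} and \S\ref{s:generic}.

\begin{proof}
If $\pi$ is tempered, then $\varphi$ is bounded and $L(s,\Ad\circ\varphi)$ is holomorphic for $\operatorname{Re}s>0$. It remains to show that each of the two hypotheses implies temperedness.

Let $G_{sc}$ be the simply connected cover of the derived group. The center of $G(\bR)$ and the image of $G_{sc}(\bR)$ generate a normal subgroup of finite index. The pullback of $\pi$ to $G_{sc}(\bR)$ is therefore a finite sum of irreducible unitary representations, conjugate under $G(\bR)$, and $\pi$ is tempered as soon as one of them is. They have integral infinitesimal character, and one of them is generic if $\pi$ is. Their parameter is the projection of $\varphi$ to the $L$-group of $G_{sc}$, so its adjoint representation is a direct summand of $\Ad\circ\varphi$. We may thus assume that $G$ is semisimple and simply connected, and use the notation of \S\ref{loc}.

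Put $\kappa=\sum_{\alpha\in\tau}\omega_\alpha$. By Theorem \ref{exponent}, the exponent of $\pi$ is $\nu=\frac12(\kappa-\theta\kappa)$. If $\pi$ is generic, then $\kappa=0$ by Lemma \ref{large}. If $L(s,\Ad\circ\varphi)$ is holomorphic at $s=1$, then $\theta\kappa=\kappa$ by Proposition \ref{kappafixed}, which applies because $\delta\tau=\tau$. In both cases $\nu=0$, and $\pi$ is tempered.
\end{proof}

Now let $G$ be a connected reductive group over a number field $E$, and let $X^*(G)_E$ be its group of $E$-rational characters. We view these as cocharacters of the center of $G^\vee$. Let $\Pi$ be a cuspidal automorphic representation of $G$. For an archimedean place $v$, fix an identification $\bar E_v\simeq\bC$ and write the parameter of $\Pi_v$ on $\bC^\times$ as
\[
\varphi_v(z)=z^{\lambda_v}\bar z^{\lambda'_v},\qquad \lambda_v-\lambda'_v\in X.
\]
Following \cite{BG}, $\Pi$ is \emph{$L$-algebraic} if $\lambda_v\in X$ for all archimedean $v$, and \emph{$C$-algebraic} if $\lambda_v\in\rho+X$ for all such $v$.

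\begin{thm}\label{global}
Let $\Pi$ be cuspidal and either $L$-algebraic or $C$-algebraic. Suppose that, at each archimedean place $v$, either $\Pi_v$ is generic or $L(s,\Ad\circ\varphi_v)$ is holomorphic at $s=1$. Then every archimedean component of $\Pi$ is essentially tempered. Moreover, there is a single $\mathsf w\in X^*(G)_E$ such that
\[
\lambda_v+\lambda'_v=\mathsf w\qquad\text{for all archimedean }v.
\]
The hypothesis at the archimedean places holds, in particular, if $G$ is quasi-split and $\Pi$ is globally generic.
\end{thm}

\begin{proof}
There is a $\chi\in X^*(G)_E\otimes\bR$ such that $\Pi^0=\Pi\otimes|\chi|^{-1}$ has unitary central character. Being cuspidal, $\Pi^0$ is unitary. The parameter of $\Pi^0_v$ is given on $\bC^\times$ by $z^{\lambda_v-\chi}\bar z^{\lambda'_v-\chi}$. Now $\chi$ vanishes on the coroots, and both $X$ and $\rho$ take integer values on them. So $\Pi^0_v$ has integral infinitesimal character. The twist affects neither genericity nor the adjoint $L$-function, and Theorem \ref{local} shows that $\Pi_v^0$ is tempered.

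Its parameter is therefore bounded, which gives $\lambda_v+\lambda'_v=2\chi$. The left side lies in $X$, because $2\rho\in X$. Since $X^*(G)_E$ is a saturated sublattice of $X$, the element $\mathsf w=2\chi$ belongs to it. Finally, the local components of a globally generic representation are generic.
\end{proof}

Thus, in any representation of the $L$-group on which $\mathsf w$ acts by scalars, all the characters $z^p\bar z^q$ of $\bC^\times$ that occur, at all archimedean places, have the same weight $p+q$. For the standard representation of $GL(n)$ this is Clozel's lemma.

\section{Exponents of unitary representations}\label{s:exponent}

In this section and the next, $G$ is semisimple and simply connected, and $\pi$, $\lambda$, $\CM$, $x$ and $\tau$ are as in \S\ref{loc}. For the moment $\lambda$ is real and dominant, but need not be integral.

\subsection{Subtracting a dominant weight}
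The following argument is adapted from \cite[\S3]{DM}, where $\mu$ is $\omega_\alpha$ or $\omega_\alpha+\omega_{\delta\alpha}$ for a simple root with $\<\lambda,\alpha^\vee\>>1$.

\begin{prop}\label{fixed}
Suppose $\pi$ is unitary. Let $\mu\in X$ be a dominant weight such that $\delta\mu=\mu$, the weight $\lambda-\mu$ is dominant, and $\Gamma(\CM(-\mu))\ne0$. Then $\theta\mu=\mu$.
\end{prop}

\begin{proof}
Let $V=\Gamma(\CB,\CO(\mu))$. Fix an isomorphism $\theta^*\CM\simeq\CM$ as in Theorem \ref{hodge}(c), and an isomorphism $\theta^*\CO(\mu)\simeq\CO(\mu)$. Together they determine an isomorphism $\theta^*\CM(-\mu)\simeq\CM(-\mu)$. We obtain linear automorphisms of $\Gamma(\CM)$, $V$ and $\Gamma(\CM(-\mu))$, all denoted $\theta$, such that
\[
\theta(vm)=\theta(v)\,\theta(m)\qquad\text{for }v\in V,\ m\in\Gamma(\CM(-\mu)).
\]

Theorem \ref{hodge}(b), applied to $\CM(-\mu)$, provides a nonzero section $m$ of $F_0(\CM(-\mu))$. By part (a), the product $vm$ is a section of $F_0\CM$ for every $v\in V$. By part (c), there is a scalar $c$ such that
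\[
\theta(v)\,\theta(m)=c\,vm\qquad\text{for all }v\in V.
\]
Hence, for all $v,v'\in V$,
\begin{equation}\label{minor}
\bigl(\theta(v)v'-\theta(v')v\bigr)\,\theta(m)=0\qquad\text{in }\Gamma(\CM(\mu)).
\end{equation}
The nonzero section $\theta(m)$ generates the irreducible $\CD_{\lambda-\mu}$-module $\CM(-\mu)$, so its germ at $x$ is nonzero. By \eqref{minor}, the section $\theta(v)v'-\theta(v')v$ of $\CO(2\mu)$ must vanish at $x$.

Up to a nonzero factor independent of $v$, the value of $\theta(v)$ at $x$ is the value of $v$ at $\theta x$. We have therefore shown that evaluation at $x$ and evaluation at $\theta x$ are proportional linear forms on $V$. In other words, $x$ and $\theta x$ have the same image under the morphism from $\CB$ to projective space defined by $\CO(\mu)$. That morphism is the projection to the partial flag variety $\CP_\mu$ attached to $\mu$, followed by a closed embedding. So the relative position $w$ of $x$ and $\theta x$ lies in the stabilizer of $\mu$ in $W$. By \eqref{wdelta}, $\theta\mu=w\delta\mu=\mu$.
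\end{proof}

\subsection{A formula for the exponent}
Write $\lambda=\sum_\alpha\lambda_\alpha\omega_\alpha$, the sum being over the simple roots, and let $\{\lambda_\alpha\}\in[0,1)$ be the fractional part of $\lambda_\alpha$. If $\alpha\in\tau$, then $\lambda_\alpha$ is an integer by the definition of $\tau$, and it is positive by Proposition \ref{standard}(a). Put
\begin{equation}\label{kappa}
\kappa=\sum_{\alpha\in\tau}\omega_\alpha+\sum_{\alpha\notin\tau}\{\lambda_\alpha\}\,\omega_\alpha .
\end{equation}
When $\lambda$ is integral the second sum is zero.

\begin{thm}\label{exponent}
If $\pi$ is unitary, then $\lambda-\kappa$ is fixed by $\theta$. Equivalently, the exponent of $\pi$ is
\[
\nu=\tfrac12(\kappa-\theta\kappa).
\]
\end{thm}

\begin{proof}
The coordinates of $\mu=\lambda-\kappa$ are nonnegative integers, so $\mu$ is a dominant element of $X$. Since $\delta\lambda=\lambda$ and $\delta\tau=\tau$, we have $\delta\kappa=\kappa$ and $\delta\mu=\mu$. The weight $\lambda-\mu=\kappa$ is dominant, and $\<\kappa,\alpha^\vee\>=1$ for $\alpha\in\tau$. Proposition \ref{standard}(a) gives $\Gamma(\CM(-\mu))\neq0$, even though $\kappa$ may lie on walls that do not contain $\lambda$. By Proposition \ref{fixed}, $\theta\mu=\mu$. The formula for $\nu$ follows from \eqref{nu}.
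\end{proof}

\subsection{Generic representations}
We include the proof of the following well-known lemma.

\begin{lemma}\label{large}
If $G$ is quasi-split and $\pi$ is generic, then $\tau$ is empty.
\end{lemma}

\begin{proof}
By the results of Kostant and Vogan \cite{Ko,V78}, a generic representation is large: its associated variety contains a regular nilpotent element. The associated variety of $\Gamma(\CM)$ lies in the image of the characteristic variety of $\CM$ under the moment map \cite{BoB}. If $\alpha\in\tau$, that characteristic variety is contained in the pullback of $T^*\CB_\alpha$. The image of $T^*\CB_\alpha$ under the moment map is $G(\bC)$-stable and has dimension at most $2\dim\CB-2$. It therefore misses the regular nilpotent orbit, which has dimension $2\dim\CB$. This is a contradiction.
\end{proof}

Without integrality we still obtain a bound. Let $\|\cdot\|$ be the norm on $X\otimes\bR$ defined by the Killing form.

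\begin{cor}
If $\pi$ is generic and unitary, with real infinitesimal character $\lambda$, then
\[
\|\nu\|\le\Bigl\|\sum_\alpha\{\lambda_\alpha\}\,\omega_\alpha\Bigr\|.
\]
\end{cor}

\begin{proof}
By Lemma \ref{large} the right side is $\|\kappa\|$. By Theorem \ref{exponent}, $\nu$ is the orthogonal projection of $\kappa$ to the $(-1)$-eigenspace of $\theta$.
\end{proof}

\section{Generic parameters on arbitrary real forms}\label{s:generic}

We no longer suppose that $\pi$ is generic or that $G$ is quasi-split. Assume that $\lambda$ is integral, so that $\kappa=\sum_{\alpha\in\tau}\omega_\alpha$, and put
\[
\xi=\lambda+\theta\lambda .
\]

\begin{lemma}\label{dominant}
Suppose $L(s,\Ad\circ\varphi)$ is holomorphic at $s=1$. Then $\xi$ is dominant, and $\<\xi,\alpha^\vee\>>0$ for every $\alpha\in\tau$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a simple root, and consider the integers
\[
a=\<\lambda,\alpha^\vee\>\ge0,\qquad b=-\<\lambda,\theta\alpha^\vee\>.
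\]
Then $\<\xi,\alpha^\vee\>=a-b$. By Proposition \ref{standard}(b), $\bC^\times$ acts on the root space $\fg^\vee_{-\alpha^\vee}$ by $z^{-a}\bar z^{-b}$, and $\varphi(j)$ carries this root space to $\fg^\vee_{\theta\alpha^\vee}$.

Suppose first that $\alpha\notin\tau$. If $\alpha$ is real, then $a-b=0$. Otherwise $\theta\alpha$ is positive, trivially when $\alpha$ is imaginary and by Proposition \ref{standard}(c) when it is complex. Then $b\le0$, and $a-b\geq0$.

Now let $\alpha\in\tau$, so that $a\ge1$. There are three cases.
\begin{enumerate}
\item[(i)] If $\alpha$ is imaginary, then $a-b=2a>0$.
\item[(ii)] If $\alpha$ is complex, then $\fg^\vee_{-\alpha^\vee}\oplus\fg^\vee_{\theta\alpha^\vee}$ is a direct summand of $\Ad\circ\varphi$, induced from $z^{-a}\bar z^{-b}$. By \eqref{factors} its $L$-factor is $\Gamma_\bC(s-\min(a,b))$, which has a pole at $s=1$ if $b\ge1$. Hence $b\le0$ and $a-b>0$.
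\item[(iii)] If $\alpha$ is real, then $\fg^\vee_{-\alpha^\vee}$ is a direct summand of $\Ad\circ\varphi$, on which $W_\bR$ acts by $|\cdot|^{-a}\sgn^{\epsilon_\alpha}$. Its $L$-factor is $\Gamma_\bR(s-a+\epsilon_\alpha)$. The integer $1-a+\epsilon_\alpha$ is at most $1$, and it is even by Proposition \ref{standard}(c). So this factor has a pole at $s=1$, and the case does not occur.\qedhere
\end{enumerate}
\end{proof}

\begin{prop}\label{kappafixed}
Suppose $L(s,\Ad\circ\varphi)$ is holomorphic at $s=1$ and $\delta\tau=\tau$. Then $\theta\kappa=\kappa$.
\end{prop}

\begin{proof}
By \eqref{wdelta}, $w(\delta\xi)=\theta\xi=\xi$. Both $\xi$ and $\delta\xi$ are dominant by Lemma \ref{dominant}, so $\delta\xi=\xi$ and $w$ fixes $\xi$. Therefore $w$ is a product of reflections in simple roots orthogonal to $\xi$. By the same lemma none of these roots lies in $\tau$, and so each of these reflections fixes $\kappa$. Since $\delta\kappa=\kappa$, we obtain $\theta\kappa=w\delta\kappa=\kappa$.
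\end{proof}

This completes the proof of Theorem \ref{local}.

\begin{remark}\label{limits}
Two natural weakenings of the hypotheses of Theorem \ref{local} are impossible. First, integrality cannot be replaced by half-integrality. The complementary series representation of $SL(2,\bR)$ with $\<\lambda,\alpha^\vee\>=\frac12$ is generic and unitary, but not tempered.

Second, the condition on the $L$-function cannot be replaced by irreducibility of the standard module. The spherical principal series of $SO(5,1)$ with infinitesimal character $(t,1,0)$ is irreducible, unitary and not tempered for $0<t<2$. At $t=1$ its infinitesimal character is integral. As the theorem requires, its adjoint $L$-function then has a pole at $s=1$, coming from a factor $\Gamma_\bC(s-1)$.
\end{remark}

\end{document}
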